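\documentclass[a4paper]{amsart}

\usepackage{amssymb,url,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\HH}{\mathbb{H}^{3}}
\newcommand{\Hbar}{\overline{\mathbb{H}}{}^{3}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Long slopes with non-geodesic cores]{Dehn fillings along arbitrarily long slopes with non-geodesic cores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Dehn filling of a cusped hyperbolic 3-manifold is hyperbolic
as soon as the slope has length greater than 6.
The core of the filling is known to be a geodesic if the normalized length of the slope is large,
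because the cone angle can then be increased from $0$ to $2\pi$.

We show that no bound on the length itself has this consequence.
For every $L$ we construct a one-cusped hyperbolic 3-manifold and a slope longer than $L$
such that the filling is hyperbolic and its core is not isotopic to a geodesic.
The construction doubles a right-angled handlebody.
A length--area estimate for the circle pattern of its faces
shows that two lifts of the core are clasped.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

A Dehn filling closes up a cusp of a hyperbolic 3-manifold by attaching a solid torus.
All 3-manifolds below are orientable.

Let $X$ be a complete hyperbolic 3-manifold of finite volume with one cusp,
and let $T$ be the boundary torus of the maximal horospherical cusp neighborhood.
A \textit{slope} $s$ is an isotopy class of essential simple closed curves on $T$.
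Its \textit{length} $|s|$ is the length of a Euclidean geodesic in this class,
and its \textit{normalized length} is $|s|/\sqrt{\area(T)}$.
We write $X(s)$ for the filling in which $s$ bounds a disk,
and $K$ for the core of the attached solid torus.
The complete metric on $X$ is regarded as a hyperbolic cone structure on $(X(s),K)$ with cone angle $0$.
A cone structure with cone angle $2\pi$ is a hyperbolic metric on $X(s)$ in which $K$ is a geodesic.

There are two standard criteria for $X(s)$ to be hyperbolic.

\begin{thm}[The $2\pi$-theorem of Gromov and Thurston; see \cite{BH}]
\label{thm:2pi}
If $|s|>2\pi$, then $X(s)$ has a metric of negative curvature in which $K$ is a geodesic.
\end{thm}

The metric is changed only inside the cusp.
Hence the same holds for several slopes on disjoint cusp neighborhoods,
with other cusps left unfilled.
By geometrization, $X(s)$ is hyperbolic.
Agol~\cite{Agol} and Lackenby~\cite{Lackenby} lowered the bound for this last conclusion to $6$.

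\begin{thm}[Hodgson and Kerckhoff~\cite{HK05}]
\label{thm:HK}
If the normalized length of $s$ is at least $7.515$,
then the complete structure can be deformed through cone structures on $(X(s),K)$
until the cone angle is $2\pi$.
In particular, $K$ is a geodesic for a hyperbolic metric on $X(s)$.
\end{thm}

Versions for several cusps and bi-Lipschitz estimates were obtained
by Hodgson and Kerckhoff~\cite{HK08} and by Futer, Purcell, and Schleimer~\cite{FPS},
again in terms of normalized length.
Hamenst\"adt and J\"ackel~\cite{HJ} fill arbitrarily many sparse cusps,
with lengths measured on the boundary of the thin part.

These results leave a question.
Does Theorem~\ref{thm:HK} hold, with some universal constant, for length in place of normalized length?
There is a reason to expect so.
As $|s|\to\infty$, the curvature of the metric in Theorem~\ref{thm:2pi} tends uniformly to $-1$,
and $K$ has an embedded tube whose radius tends to infinity.
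We know of no answer in the literature.
Our main result is that the answer is negative.

\begin{thm}
\label{thm:main}
For every $L>0$, there are a one-cusped hyperbolic 3-manifold $X$ of finite volume
and a slope $s$ with $|s|>L$ such that $X(s)$ is hyperbolic,
but the core $K$ is not a geodesic for any hyperbolic metric on $X(s)$.
In particular, $K$ is not isotopic to a closed geodesic,
and the cone angle along $K$ cannot be increased from $0$ to $2\pi$.
\end{thm}

The metrics of Theorem~\ref{thm:2pi} are correspondingly far from the hyperbolic ones.

\begin{cor}
\label{cor:pinched}
Let $\epsilon>0$ and $J>1$.
If $L$ is large, then the manifold $X(s)$ constructed for Theorem~\ref{thm:main}
has a metric $g$ with the following properties.
It agrees with the metric of $X$ outside the cusp,
its sectional curvatures lie in $[-1-\epsilon,-1+\epsilon]$,
and $K$ is a geodesic of $g$.
However, $g$ is not $J$-bi-Lipschitz equivalent to a hyperbolic metric.
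\end{cor}

The method comes from Yoshida~\cite{Yoshida}.
He builds cone-manifolds by doubling one checkerboard colored polyhedron twice,
and he reads from the circles bounding its faces that two cone loci run into each other.
We also reduce the problem to one checkerboard colored block,
and we detect from its circle pattern that two strands of the core have passed through each other.
In \cite{Yoshida} the pattern has few circles and is computed explicitly.
For a long slope the strands are far apart,
so the crossing has to be forced by the combined effect of many other strands.
We arrange these at many scales,
and we replace the computation by a length--area estimate
of the kind used by Rodin and Sullivan~\cite{RS} and by He and Schramm~\cite{HS}.

To obtain finite volume we use the circle packings of Brooks~\cite{Brooks},
in the manner of Purcell and Souto~\cite{PS}.
Hoffman and Purcell~\cite{HP} used such packings to construct long exceptional slopes.
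Burton and Purcell~\cite{BP} produced self-intersecting geodesic arcs
by moving the generators of a Kleinian group.
Almost hyperbolic metrics that are far from hyperbolic ones
were constructed by a different method in \cite{HJ}.

\section{A trivial tangle with long meridians}
\label{section:tangle}

Fix $L\geq 10$.
We use the upper half-space model and write $\Hbar=\HH\cup\Chat$.
For a closed round disk $D\subset\Chat$,
let $h(D)\subset\Hbar$ be the closed half-space that meets $\Chat$ in $D$.

A \textit{pair} consists of two closed disks $D^{+},D^{-}\subset\C$ of the same radius $r$
that are externally tangent at a point $c$.
Let $p$ be the inversion in $\partial D^{+}$ followed by the reflection in the common tangent line at $c$.
For a suitable $\zeta$ with $|\zeta|=1$, the coordinate $w=\zeta r/(z-c)$ gives
\[
D^{\pm}=\{\mp\operatorname{Re}w\geq 1/2\},\qquad p(w)=w+1 .
\]
Let $B$ be the closed horoball at $c$ of Euclidean diameter $Lr$.
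In the coordinate $w$ it is bounded by the horosphere at height $1/L$.
Hence $p$ translates $\partial B$ by the distance $L$.
We call $h(D^{+})\cup h(D^{-})\cup B$ the \textit{hull} of the pair.
The hull is compact, meets $\Chat$ only in $D^{+}\cup D^{-}$,
and lies in the half-ball of radius $Lr$ centered at $c$.

A finite family of pairs $D_{i}^{\pm}$ $(1\leq i\leq k)$ is \textit{sparse} if the hulls are disjoint.
In this case the elements $p_{i}$ freely generate a geometrically finite group $G$.
The complement of the half-spaces $h(D_{i}^{\pm})$ is a fundamental domain,
and the horoballs $B_{i}$ project to disjoint embedded cusp neighborhoods.

Let $\overline{N}_{0}$ be the union of $\HH/G$ and its conformal boundary.
For $k=1$ it is a ball with a diameter removed.
In general it is a boundary connected sum of $k$ such spaces.
Thus
\[
\overline{N}_{0}=B^{3}\setminus(t_{1}\cup\dots\cup t_{k}),
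\]
where the arcs $t_{i}$ form a trivial tangle and $p_{i}$ is a meridian of $t_{i}$.
The planes bounding $h(D_{i}^{\pm})$ are identified to a disk $W_{i}\subset B^{3}$,
and these disks are disjoint.
The boundary of $W_{i}$ consists of $t_{i}$ and an arc $\sigma_{i}$ on the sphere $S=\partial B^{3}$.

The sphere $S$ is a Riemann surface, and we call the endpoints of the $t_{i}$ its \textit{punctures}.
Away from them, $S$ is obtained from
$\Omega=\Chat\setminus\bigcup_{i}\operatorname{int}D_{i}^{\pm}$
by gluing $\partial D_{i}^{+}$ to $\partial D_{i}^{-}$.
The gluing map is the Euclidean reflection in the common tangent line.
The Dirichlet integral of a function $u$ on $S$ is
\[
\mathcal{D}(u)=\int_{\Omega}|\nabla u|^{2}\,dx\,dy .
\]

\begin{prop}
\label{prop:energy}
For every $\eta>0$, there are a sparse family of pairs,
disjoint smooth arcs $c_{1},c_{2}\subset S$,
and a smooth function $u\colon S\to\mathbb{R}$ with the following properties.
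\begin{enumerate}
\item The arc $c_{i}$ joins the endpoints of $t_{i}$ and contains no other puncture.
The loops $t_{1}\cup c_{1}$ and $t_{2}\cup c_{2}$ have linking number $\pm1$.
\item We have $u=0$ near $c_{1}$ and $u=1$ near $c_{2}$,
and $u$ is constant near each puncture.
\item $\mathcal{D}(u)<\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with any sparse family of two pairs.
Denote its sphere by $S_{0}$ and its planar region by $\Omega_{0}$.
Choose an arc $c_{1}$ that joins the endpoints of $t_{1}$, avoids those of $t_{2}$,
and crosses $\sigma_{2}$ exactly once.
Join the endpoints of $t_{2}$ by an arc $c_{2}$ disjoint from $c_{1}$.
After $c_{2}$ is pushed out of $B^{3}$,
the loop $t_{2}\cup c_{2}$ is homotopic in the complement of $t_{1}\cup c_{1}$
to the boundary of $W_{2}$ extended slightly outward.
The loop $t_{1}\cup c_{1}$ crosses this disk once.
This proves (1), and the argument remains valid
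when we add pairs that are disjoint from $c_{1}\cup c_{2}$.

Take a smooth function $u_{0}$ on $S_{0}$ equal to $0$ near $c_{1}$ and to $1$ near $c_{2}$.
Let $O=(\C\cap\operatorname{int}\Omega_{0})\setminus(c_{1}\cup c_{2})$.
Choose a compact set $A\subset O$
outside which the Dirichlet integral of $u_{0}$ is less than $\eta/4$.
Let $\chi$ be a smooth function with compact support in $O$ that equals $1$ near $A$.
Let $v$ be the piecewise linear interpolant of $u_{0}$ on a fine equilateral grid, and put
\[
u_{1}=\chi v+(1-\chi)u_{0}.
\]
As the mesh tends to zero, $\nabla u_{1}-\nabla u_{0}$ tends to zero uniformly.
Let $V$ be the union of the open grid triangles whose closures meet $A$.
For a sufficiently fine grid,
$V\subset O$, the function $u_{1}$ is affine on each component of $V$,
and its Dirichlet integral outside $V$ is less than $\eta/2$.

We now add pairs in $V$ in successive rounds.
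Let $V_{j}$ be the open set obtained from $V$ by removing the disks added in the first $j$ rounds.
The existing hulls are compact and disjoint from $V_{j}$.
By the Vitali covering theorem,
there are finitely many disjoint closed round disks $U\subset V_{j}$
that cover half of the area of $V_{j}$
and whose half-spaces $h(U)$ miss all existing hulls.
For each such disk $U$, of radius $\rho$,
add a pair of radius $\rho/L$ that is tangent at the center of $U$.
Choose its common tangent line parallel to $\nabla u_{1}$,
or arbitrarily if this gradient is zero.
The new hull lies in $h(U)$, so the family remains sparse.
The pair covers the proportion $2/L^{2}$ of $U$.
Hence
\[
\area(V_{j+1})\leq(1-L^{-2})\area(V_{j}).
\]
We stop when the Dirichlet integral of $u_{1}$ over $V_{j}$ is less than $\eta/2$.

On each new pair, $u_{1}$ is invariant under the reflection in the common tangent line.
Therefore its restriction to the new region $\Omega$
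defines a continuous function on the new sphere $S$.
This function is locally Lipschitz away from the punctures
and has Dirichlet integral less than $\eta$.
Points have zero capacity,
so it can be approximated in the Dirichlet norm by smooth functions
that are constant near the punctures and are unchanged near $c_{1}\cup c_{2}$.
A close approximation is the required $u$.
\end{proof}

\section{A right-angled handlebody}
\label{section:block}

There is a universal constant $C$ such that
\begin{equation}
\label{eq:fat}
\diam(U)^{2}\leq C\area(U)
\end{equation}
whenever $U\subset\C$ is the image of a closed round disk
under a $2$-quasiconformal homeomorphism of $\Chat$.
Indeed, after composing with a M\"obius transformation we may assume that the map fixes $\infty$,
and it is then uniformly quasisymmetric~\cite{Heinonen}.
We apply Proposition~\ref{prop:energy} with $\eta=1/(512C)$.

We first connect the arcs $t_{i}$.
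Let $w_{i}$ be the coordinate associated with the $i$-th pair, and put
$d_{i}^{\pm}=\{\pm\operatorname{Im}w_{i}\geq\tau\}$.
For large $\tau$ these are small round disks invariant under $p_{i}$.
Their images in $S$, denoted by the same symbols,
are disjoint disks around the endpoints of $t_{i}$.
We take $\tau$ so large that the following hold.
\begin{itemize}
\item The half-spaces $h(d_{i}^{\pm})$ miss the hulls and the half-spaces $h(d_{j}^{\pm})$ of the other pairs.
\item The function $u$ is constant near each $d_{i}^{\pm}$.
\item The arcs $c_{1}$ and $c_{2}$ meet these disks only in four terminal segments.
\end{itemize}

For $1\leq i<k$, cut off from $\overline{N}_{0}$ the half-spaces over $d_{i}^{+}$ and $d_{i+1}^{-}$.
Glue the two resulting totally geodesic surfaces by $w_{i+1}=w_{i}-2\tau\sqrt{-1}$.
This map conjugates $p_{i}$ to $p_{i+1}$ and matches $B_{i}$ with $B_{i+1}$.
We obtain a geometrically finite manifold $N=\HH/\Gamma$ with a single cusp, of rank one.
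The cusp has an embedded horospherical neighborhood on whose boundary the meridian has length $L$.

Topologically, the union of $N$ and its conformal boundary is $H\setminus\kappa$.
Here $H$ is the handlebody obtained from $B^{3}$ by identifying $d_{i}^{+}$ with $d_{i+1}^{-}$,
and $\kappa=t_{1}\cup\dots\cup t_{k}$ is a properly embedded arc.
We regard $\supp du$ as a subset of $\partial H$.

In a coordinate in which the meridian is $w\mapsto w+1$,
the limit set of $\Gamma$ lies in a horizontal strip, apart from $\infty$.
Choose two invariant half-planes, one on each side of the strip,
at distance at least $1$ from it,
and so far out that they project into $d_{1}^{-}$ and $d_{k}^{+}$.
We call them and their $\Gamma$-translates the \textit{end disks}.

A \textit{circle packing} on the conformal boundary is an invariant family of round disks
with disjoint interiors and finitely many orbits,
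whose complementary regions in the domain of discontinuity are curvilinear triangles.
Fix a smooth conformal metric on $\partial H$.
We use the theorem of Brooks in the following form.

\begin{thm}[Brooks~\cite{Brooks}; see also \cite{Kapovich,PS}]
\label{thm:brooks}
For every $\delta>0$, there are a $(1+\delta)$-quasiconformal homeomorphism $f$ of $\Chat$
conjugating $\Gamma$ to a Kleinian group $\Gamma_{\delta}$,
and a circle packing for $\Gamma_{\delta}$, with the following properties.
The images of the end disks belong to the packing.
The preimage of every other disk of the packing has diameter less than $\delta$ in $\partial H$.
\end{thm}

The two properties are obtained from the first step of Brooks's construction.
One starts with the disks at the punctures
and adds small disks until every complementary region has three or four sides.
The deformation keeps these disks round,
and all later disks are inserted in the four-sided regions.

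Consider a cell decomposition of $\partial H$ with $4$-valent vertices,
whose closed $2$-cells are colored black and white in checkerboard fashion.
Let $\mathcal{V}$ be its vertex set.
Suppose that $\kappa$ ends in the interiors of two black cells, which we call the \textit{end cells}.
Put
\[
P=H\setminus\mathcal{V},\qquad P'=P\setminus\kappa .
\]
A \textit{right-angled structure} on $P$ or $P'$ is a complete hyperbolic metric of finite volume
in which the $2$-cells are totally geodesic and meet at right angles.
We write $\osc(u,F)=\max_{F}u-\min_{F}u$.

\begin{prop}
\label{prop:block}
There is such a cell decomposition with the following properties.
\begin{enumerate}
\item The white cells are triangles, and the end cells lie in $d_{1}^{-}$ and $d_{k}^{+}$.
\item The manifold $P'$ has a right-angled structure.
The cusp at $\kappa$ has an embedded horospherical neighborhood
that meets $\partial P'$ only in the end cells, orthogonally,
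and on whose boundary the meridian has length $L-1$.
\item The cells that meet $\supp du$ are disjoint from all $d_{i}^{\pm}$.
If $\mathcal{F}$ is the set of these cells, then
\[
\sum_{F\in\mathcal{F}}\osc(u,F)^{2}<\frac{1}{128}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:brooks} with small $\delta$, and color the disks of the packing black.
For each complementary triangle,
take the disk that contains it and whose boundary passes through its three vertices.
Color these disks white.
The white disks have disjoint interiors,
and their boundaries are orthogonal to those of the adjacent black disks.
Removing the open half-spaces over all black and white disks
leaves a right-angled manifold of finite volume, as in \cite{Brooks,PS}.

A black disk and an adjacent white disk overlap in a lens.
The bisecting arcs of these lenses define a checkerboard cell decomposition,
whose vertices are the points of tangency.
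We pull it back to $\partial H$ by $f$.
The right-angled manifold is then $P'$, and its faces correspond to the cells.
Each cell $F$ lies in the preimage $U_{F}$ of its disk.
This proves (1).

Normalize $f$ so that it tends to the identity as $\delta\to0$.
At most one of the three black disks around a triangle is an end disk.
If their Euclidean radii are $r_{1}\leq r_{2}\leq r_{3}$,
the white disk has radius
$\sqrt{r_{1}r_{2}r_{3}/(r_{1}+r_{2}+r_{3})}\leq\sqrt{r_{1}r_{2}}$.
Hence all the sets $U_{F}$ other than the end disks have diameters tending to zero.
In particular, the first assertion of (3) holds for small $\delta$.

On a small set, our conformal metric is nearly a constant multiple of the Euclidean metric of a M\"obius chart.
By \eqref{eq:fat}, we have $\diam(U_{F})^{2}\leq 2C\area(U_{F})$ for $F\in\mathcal{F}$.
The sets $U_{F}$ of one color have disjoint interiors,
and $|\nabla u|$ is uniformly continuous.
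Therefore
\[
\limsup_{\delta\to0}\sum_{F\in\mathcal{F}}\osc(u,F)^{2}
\leq 2\cdot 2C\,\mathcal{D}(u)<4C\eta=\frac{1}{128}.
\]
This proves (3).

It remains to find the cusp neighborhood.
The map $f$ has an equivariant extension $\Phi$ to $\Hbar$
whose bi-Lipschitz constant on $\HH$ tends to $1$~\cite[Appendix B]{McMullen}.
These extensions tend uniformly to the identity of $\Hbar$.
Let $\mathcal{B}$ be the union of the horoballs over the cusp neighborhood of $N$.
The horoball on whose boundary a parabolic element $q$ has translation length $\lambda$ is
\[
\{x\mid \sinh(d(x,qx)/2)\leq\lambda/2\}.
\]
Thus, for small $\delta$, each horoball for $\Gamma_{\delta}$ with meridian length $L-1$
lies in the $\Phi$-image of the corresponding horoball of $\mathcal{B}$.
So these horoballs are disjoint.

Choose a compact subset $E$ of the domain of discontinuity of $\Gamma$
whose translates cover the complement of the interiors of the end disks in that domain.
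It has a neighborhood in $\Hbar$ disjoint from $\mathcal{B}$.
Every black or white disk other than an end disk has a translate that meets $f(E)$,
and the diameter of this translate tends to zero.
Hence its half-space misses the new horoballs for small $\delta$.

Finally, consider an end disk in a coordinate in which its stabilizer is generated by $w\mapsto w+1$.
For small $\delta$, it is still at distance at least $1/2$ from the finite part of the limit set.
The horoball at $\infty$ meets its boundary plane orthogonally.
Every other horoball is based at a limit point and has diameter at most $1/(L-1)$.
So it misses the half-space over the end disk.
This proves (2).
\end{proof}

We fix this cell decomposition.
Let $DP$ be the double of $P$ along the black cells.
The double of $\kappa$ is a knot $K\subset DP$,
and the corresponding double of $P'$ is $DP'=DP\setminus K$.

\begin{prop}
\label{prop:filled}
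The manifold $P$ has a right-angled structure.
\end{prop}

\begin{proof}
Double $DP'$ along its boundary, which consists of the white cells.
This is the ``double of double'' of \cite{Yoshida}.
The result is a hyperbolic manifold of finite volume,
with two disjoint cusp neighborhoods coming from $\kappa$.
Their meridians have length $L-1>2\pi$.
Filling these meridians gives the double $Z$ of $DP$.
By Theorem~\ref{thm:2pi}, $Z$ has a complete negatively curved metric of finite volume,
with cusps at $\mathcal{V}$.
Hence $Z$ is irreducible, atoroidal, and not Seifert fibered.
Under these conditions, Thurston's hyperbolization theorem
for manifolds with right-angled mirror boundary~\cite{Kapovich}
gives a right-angled structure on $P$.
\end{proof}

Each white triangle doubles to a thrice-punctured sphere in $\partial DP$.
Each vertex belongs to two white triangles, so the number of triangles is even.
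Glue the components of $\partial DP$ in pairs by orientation-reversing homeomorphisms.
Let $Y$ be the resulting manifold, and put $Y'=Y\setminus K$.
A homeomorphism between hyperbolic thrice-punctured spheres is isotopic to an isometry.
Therefore both $Y$ and $Y'$ are complete hyperbolic manifolds of finite volume,
assembled from the right-angled structures on $P$ and $P'$, respectively.

The cusp of $Y'$ at $K$ has an embedded neighborhood with meridian length $L-1$.
By Theorem~\ref{thm:2pi}, $K$ is a closed geodesic for a complete negatively curved metric on $Y$.
So it is neither trivial nor peripheral,
and it represents a loxodromic element for the hyperbolic structure on $Y$.

\section{Linking of two lifts of the core}
\label{section:link}

Consider a knot in a complete hyperbolic 3-manifold that represents a loxodromic element.
A \textit{lift} is a component of its preimage in $\HH$.
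The closure $\overline{\ell}$ of a lift $\ell$ is an arc in $\Hbar$ with two endpoints on $\Chat$.
In this section we view $\Hbar$ as the unit ball of the Klein model.

Suppose that a round circle separates the endpoints of a lift $\ell_{1}$ from those of a lift $\ell_{2}$.
Close up each $\overline{\ell}_{i}$ by a path in $\Chat$ on its own side of the circle.
The linking number of the two loops does not depend on the choice of these paths.
We say that $\ell_{1}$ and $\ell_{2}$ are \textit{clasped}
if this number is nonzero for some such circle.

\begin{thm}
\label{thm:clasp}
The knot $K\subset Y$ has two clasped lifts.
\end{thm}

The following lemma explains how we will use this.

\begin{lem}
\label{lem:obstruction}
Let $M$ be a closed hyperbolic 3-manifold,
and suppose that a knot $K\subset M$ has two clasped lifts.
Then the same is true of $\phi(K)$ for every homeomorphism $\phi$ of $M$.
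Moreover, $K$ is not a geodesic for any hyperbolic metric on $M$.
\end{lem}

\begin{proof}
By Mostow rigidity, we may compose $\phi$ with an isometry
and assume that it is homotopic to the identity.
It then has a lift at bounded distance from the identity.
This lift extends to a homeomorphism of $\Hbar$ that fixes $\Chat$ pointwise,
and so it preserves the linking number.

For two geodesic lifts, the two loops lie on opposite sides of a Euclidean plane.
Hence they are not clasped.
If $K$ were a geodesic for some hyperbolic metric,
Mostow rigidity would give a homeomorphism taking $K$ to a geodesic of the given metric.
This contradicts the first assertion.
\end{proof}

We now describe the two lifts.
The universal covers of $P$ and $DP$ develop to convex polyhedra $Q\subset Q_{1}$
in the universal cover $\HH$ of $Y$.
Let $\overline{Q}$ be the closure of $Q$ in $\Hbar$.
Faces of $Q$ are taken to include their ideal vertices.
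For a face $F$, let $D_{F}\subset\Chat$ be the disk bounded by the plane of $F$
on the side opposite to $Q$.
In the double of $DP$, the faces of one color form an embedded totally geodesic surface.
Hence the disks $D_{F}$ of one color have disjoint interiors.

Place the origin $o$ of the Klein model in the interior of $Q$.
Radial projection is a homeomorphism $\varpi\colon\partial\overline{Q}\to\Chat$,
and $\varpi(F)\subset D_{F}$ for every face $F$.

The universal cover $\widetilde{H}$ of $H$ is identified with the union of $Q$ and its ideal vertices.
It is a tree of copies of $B^{3}$, glued along the disks $d_{i}^{\pm}$.
Fix one copy $B_{0}$.
Behind each glued disk of $B_{0}$ there is a simply connected \textit{branch} of $\widetilde{H}$,
and these branches are disjoint.
For $i=1,2$, let $\kappa_{i}$ be the lift of $\kappa$ that contains $t_{i}\subset B_{0}$.
It enters each copy of $B^{3}$ at most once,
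so $\kappa_{1}\neq\kappa_{2}$.
Let $A_{i}^{\pm}$ be the black faces on which $\kappa_{i}$ ends,
and let $\ell_{i}$ be the lift of $K$ that contains $\kappa_{i}$.

The set $\partial B_{0}\cap\partial\overline{Q}$ is a sphere with finitely many holes.
The function $u$ is defined on it and is constant near each boundary circle.
Extend $u$ to a continuous function $\widetilde{u}$ on $\partial\overline{Q}$
that is constant on each complementary disk.
By Proposition~\ref{prop:block}, we have $\widetilde{u}=0$ on $A_{1}^{\pm}$ and $\widetilde{u}=1$ on $A_{2}^{\pm}$.
We also regard the cells in $\mathcal{F}$ as faces of $Q$ lying in $\partial B_{0}$.

\begin{lem}
\label{lem:loops}
There are disjoint compact connected sets $C_{1},C_{2}\subset\Chat$ with the following properties.
\begin{enumerate}
\item The function $\widetilde{u}\circ\varpi^{-1}$ equals $0$ on $C_{1}$ and $1$ on $C_{2}$.
\item The endpoints of $\ell_{i}$ are joined by a path $\gamma_{i}'\subset C_{i}$,
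and the loops $\overline{\ell}_{1}\cup\gamma_{1}'$ and $\overline{\ell}_{2}\cup\gamma_{2}'$
are disjoint and have linking number $\pm1$.
\end{enumerate}
\end{lem}

\begin{proof}
Whenever a terminal segment of $c_{i}$ lies in a glued disk,
replace it by a path that runs along the boundary of the branch behind that disk
to the endpoint of $\kappa_{i}$.
This gives a path $\gamma_{i}\subset\partial\widetilde{H}$ that joins the endpoints of $\kappa_{i}$
and on which $\widetilde{u}$ is constant.
Each branch is simply connected and meets at most one of the loops $\kappa_{i}\cup\gamma_{i}$.
So these loops are homotopic, through disjoint pairs, to the loops $t_{i}\cup c_{i}$ in $B_{0}$.
Their linking number is $\pm1$ by Proposition~\ref{prop:energy}.
Put
\[
C_{i}=\varpi(A_{i}^{-}\cup\gamma_{i}\cup A_{i}^{+}).
\]
Then (1) holds, and hence $C_{1}\cap C_{2}=\emptyset$.

The reflections in the planes of $A_{i}^{+}$ and $A_{i}^{-}$ preserve $Q_{1}$ and $\ell_{i}$.
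The line $\ell_{i}$ is the orbit of $\kappa_{i}$ under the dihedral group that they generate.
Thus $\ell_{i}\setminus\kappa_{i}$ consists of two tails, one beyond each plane.
The segment from $o$ to a point of a tail lies in the convex set $Q_{1}$.
The plane of $A_{i}^{\pm}$ meets $Q_{1}$ only in $A_{i}^{\pm}$.
Hence the segment leaves $Q$ through that face.
It follows that each tail, together with its endpoint,
lies in the cone from $o$ over the corresponding face.

Extend $\varpi(\gamma_{i})$ inside $\varpi(A_{i}^{\pm})$
to a path $\gamma_{i}'$ joining the endpoints of $\ell_{i}$.
Now apply the radial deformation retraction of $\Hbar$ onto $\overline{Q}$.
The moving part of the $i$-th loop stays in the cone over $C_{i}$ and outside the interior of $Q$.
So the two loops remain disjoint.
At the end, the $i$-th loop is $\kappa_{i}\cup\gamma_{i}$ with a closed path inserted in each of $A_{i}^{\pm}$.
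These faces are disks, so the inserted paths can be removed.
This proves (2).
\end{proof}

By a \textit{round metric} we mean the image of the metric of the unit sphere
under a M\"obius transformation.

\begin{lem}
\label{lem:round}
Suppose that no round circle separates $C_{1}$ from $C_{2}$.
Then there is a round metric in which
every compact set separating $C_{1}$ from $C_{2}$ has diameter at least $\pi/4$.
\end{lem}

\begin{proof}
Choose a M\"obius coordinate $z$ such that
$\infty\in C_{1}$, $0\in C_{2}$, and $\max_{C_{2}}|z|=1$.
If $C_{1}$ missed the closed unit disk, a slightly larger circle would separate the two sets.
Hence both sets meet the unit circle.
In the standard spherical metric for this coordinate,
each of them contains a pole and a point of the equator.
So each has diameter at least $\pi/2$.

A set of diameter less than $\pi/4$ lies in a closed disk of diameter less than $\pi/2$.
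The complement of this disk is connected and meets both $C_{1}$ and $C_{2}$.
Thus such a set does not separate them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clasp}]
By Lemma~\ref{lem:loops}, it suffices to find a round circle that separates $C_{1}$ from $C_{2}$.
Suppose that there is none, and use the metric of Lemma~\ref{lem:round}.

Let $r_{F}\in(0,\pi)$ be the radius of $D_{F}$.
Its area is $2\pi(1-\cos r_{F})\geq 4r_{F}^{2}/\pi$.
The disks of each color have total area at most $4\pi$.
Hence
\[
\sum_{F\in\mathcal{F}}r_{F}^{2}\leq 2\pi^{2}.
\]

Let $t\in(0,1)$ be a regular value of $u$.
The level set $\widetilde{u}^{-1}(t)$ is a finite union of disjoint Jordan curves,
covered by the faces $F\in\mathcal{F}$ with $t\in u(F)$.
Its image under $\varpi$ separates $C_{1}$ from $C_{2}$.
Since $\Chat$ is a sphere, one of the curves in this image already separates them.
That curve is connected and is covered by the disks $D_{F}$ with $t\in u(F)$.
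Lemma~\ref{lem:round} gives
\[
\frac{\pi}{4}\leq\sum_{F\in\mathcal{F},\ t\in u(F)}2r_{F}.
\]
Almost every $t$ is a regular value.
Integrating over $(0,1)$ and using Proposition~\ref{prop:block}(3), we obtain
\[
\frac{\pi}{4}
\leq 2\sum_{F\in\mathcal{F}}r_{F}\osc(u,F)
<2\sqrt{2\pi^{2}}\sqrt{\frac{1}{128}}
=\frac{\pi}{4}.
\]
This is a contradiction.
\end{proof}

It remains to fill the auxiliary cusps.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a sequence of slopes on each cusp of $Y$, with lengths tending to infinity.
Let $M_{j}$ be the closed manifold obtained by filling $Y$ along the $j$-th slopes.
Let $X_{j}=M_{j}\setminus K$ be obtained by filling $Y'$ along the same slopes.
By Thurston's hyperbolic Dehn surgery theorem~\cite{Thurston,BenP},
both manifolds are hyperbolic for large $j$,
and they converge geometrically to $Y$ and $Y'$, respectively.
In particular, $X_{j}$ has one cusp,
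and the meridian $s$ of $K$ satisfies $|s|>L-2$ for large $j$.
We have $X_{j}(s)=M_{j}$.

The developing maps of $M_{j}$, restricted to the universal cover of a compact core of $Y$ containing $K$,
converge uniformly on compact sets to that of $Y$.
The holonomies also converge.
Let $\ell_{1}$ and $\ell_{2}$ be the clasped lifts of Theorem~\ref{thm:clasp},
and let $\ell_{i}^{j}$ be the image of $\ell_{i}$ under the $j$-th developing map.
Then $\ell_{i}^{j}$ is a lift of $K\subset M_{j}$.
It is the orbit of a compact arc under a loxodromic element,
and both the arc and the element converge to those for $\ell_{i}$.
Hence $\overline{\ell}{}_{i}^{j}$ converges uniformly to $\overline{\ell}_{i}$ as a path in $\Hbar$.

For large $j$, the same round circle separates the endpoints,
and the linking number is unchanged.
So $\ell_{1}^{j}$ and $\ell_{2}^{j}$ are clasped.
By Lemma~\ref{lem:obstruction}, $K$ is not a geodesic for any hyperbolic metric on $M_{j}$.
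Since $L\geq10$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pinched}]
Take an embedded horospherical torus on which $s$ has length $\pi e^{R}$,
where $R\to\infty$ as $L\to\infty$.
Fix a smooth function $\chi$ that equals $1$ on $(-\infty,-1]$ and $0$ on $[-1/2,\infty)$.
For $0\leq r\leq R$, put
\[
a(r)=\frac{e^{r}-\chi(r-R)e^{-r}}{2},\qquad
b(r)=\frac{e^{r}+\chi(r-R)e^{-r}}{2}.
\]
Consider the metric $dr^{2}+a^{2}d\theta^{2}+b^{2}dz^{2}$, with $\theta$ taken modulo $2\pi$.
Its quotient by a suitable screw motion is a solid torus that can be glued in place of the cusp.
This defines $g$.
The core $K$ is a geodesic with an embedded tube of radius $R$.
In the tube, the sectional curvatures lie between the least and the greatest of
$-a''/a$, $-b''/b$, and $-a'b'/(ab)$.
These are $-1+O(e^{-2R})$.

Suppose that $\phi$ is a $J$-bi-Lipschitz homeomorphism
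from $(X(s),g)$ to $X(s)$ with its hyperbolic metric.
Distinct lifts of $\phi(K)$ are $J$-quasigeodesics at distance at least $2R/J$ from each other.
Each lies within a distance $\rho(J)$ of the geodesic with the same endpoints,
where $\rho(J)$ depends only on $J$.
If $R>J\rho(J)$, we can move any two lifts to their geodesics by nearest point projection
while keeping them disjoint.
So no two lifts of $\phi(K)$ are clasped.
This contradicts Lemma~\ref{lem:obstruction}.
\end{proof}

\begin{rem}
By Theorem~\ref{thm:HK}, the cusp torus of $X$ has area greater than $(|s|/7.515)^{2}$.
Thus examples as in Theorem~\ref{thm:main} cannot have bounded volume as $L\to\infty$.
Our proof shows that no cone structure with cone angle $2\pi$ exists.
It does not determine the angle at which the deformation from the complete structure stops.
\end{rem}

\end{document}
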